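\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\tG}{{\widetilde G}}
\newcommand{\tN}{{\widetilde{\mathcal N}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Orb}{\mathbb{O}}
\newcommand{\Waff}{W_{\mathrm{aff}}}
\newcommand{\Saff}{S_{\mathrm{aff}}}
\newcommand{\Wm}{{}^0W}
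\newcommand{\WmJ}{{}^0W^J}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\IW}{\mathcal{IW}}
\newcommand{\Db}{D^{\mathrm b}}
\newcommand{\Kb}{K^{\mathrm b}}
\newcommand{\Dmix}{D^{\mathrm{mix}}}
\newcommand{\Coh}{\mathsf{Coh}}
\newcommand{\md}{\mathsf{mod}}
\newcommand{\Av}{\mathsf{Av}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\simto}{\xrightarrow{\sim}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Spec}{Spec}

\title{Langlands duality for arbitrary parahoric subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $G$ be a simply connected quasi-simple group, with Langlands dual $G^\vee$. Sheaves on the partial affine flag variety of a parahoric subgroup contained in $G^\vee[[t]]$ are described by coherent sheaves on a cotangent bundle $T^*(G/P)$. In this paper we construct the object that replaces $T^*(G/P)$ for an \emph{arbitrary} parahoric subgroup. It is a twisted noncommutative crepant resolution of a cover of a nilpotent orbit, and this orbit may be rigid. We prove the Arkhipov--Bezrukavnikov--Ginzburg equivalence for every parahoric subgroup, with coefficients of characteristic $0$ or of odd very good characteristic. In characteristic $0$ we prove a monoidal derived Satake equivalence for every parahoric subgroup. As an application, we obtain noncommutative crepant resolutions of several rigid nilpotent orbits of exceptional type.
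\end{abstract}

\section{Introduction}

\subsection{Springer resolutions and affine flag varieties}

Let $G$ be a simply connected quasi-simple group over an algebraically closed field $\bk$, with Lie algebra $\fg$, and let $LG^\vee$ be the loop group of its Langlands dual. In the geometric Langlands program, the Iwahori subgroup of $LG^\vee$ corresponds to the Springer resolution $\tN=T^*(G/B)$. Equivariant coherent sheaves on $\tN$ describe Iwahori-constructible sheaves on the affine Grassmannian~\cite{ABG,ARd,MR2} and Iwahori--Whittaker sheaves on the affine flag variety~\cite{AB}. Those on $\tN\times^L_\fg\tN$ describe the affine Hecke category~\cite{Be2}.

For a parahoric subgroup contained in $G^\vee[[t]]$, the role of $\tN$ is played by some $T^*(G/P)$. The equivalence on the affine Grassmannian was proved in this generality, with modular coefficients, by Achar--Cooney--Riche~\cite{ACR}. For Hecke categories, the case of $G^\vee[[t]]$ itself is the derived Satake equivalence of Bezrukavnikov--Finkelberg~\cite{BF}. The intermediate cases were conjectured in~\cite{Be2} and proved by Bezrukavnikov--Losev~\cite{BL} and Chen--Dhillon~\cite{CD}.

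Outside type $A$, there are parahoric subgroups that are not conjugate to a subgroup of $G^\vee[[t]]$. In type $E_8$ this is so for eight of the nine maximal ones. The reductive quotient of such a maximal parahoric subgroup is not a Levi subgroup of $G^\vee$, so it determines no parabolic subgroup of $G$. As far as we know, no dual description of the corresponding categories has appeared in the literature.

\subsection{Parahoric analogue}

This paper gives such a description for all parahoric subgroups. Let $\bP_J$ be the standard parahoric subgroup attached to a set $J$ of affine simple reflections, with Weyl group $W_J$. We define an algebra $A_J$ as an explicit quotient of the endomorphism algebra of a tilting bundle on $\tN$, and prove three theorems.
\begin{enumerate}
\item The algebra $A_J$ is a twisted noncommutative crepant resolution of a finite cover of a nilpotent orbit $\Orb_J$. The Springer representation of $\Orb_J$ is the truncated induction of the sign character of $W_J$ (Theorem~\ref{thm:nccr}).
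\item Graded equivariant $A_J$-modules describe mixed $J$-Whittaker sheaves on the affine Grassmannian, and also mixed Iwahori--Whittaker sheaves on $LG^\vee/\bP_J$ (Theorem~\ref{thm:abg}).
\item In characteristic $0$, for all $J$ and $K$ there is an equivalence
\[
\Db_c(\bP_J\backslash LG^\vee/\bP_K)\;\cong\;\Db\md^G\bigl(A_J^{\mathrm{op}}\otimes^L_{\bk[\fg]}A_K\bigr),
\]
and these equivalences turn convolution into the tensor product of bimodules (Theorem~\ref{thm:hecke}).
\end{enumerate}
The first two theorems hold in characteristic $0$ and in odd very good characteristic. When $\bP_J\subset G^\vee[[t]]$, the algebra $A_J$ is derived equivalent to $T^*(G/P)$, and we recover the known descriptions.

\subsection{Applications}

The derived category of graded equivariant $A_J$-modules acquires an exotic t-structure whose heart is a highest weight category (Corollary~\ref{cor:hw}). This extends the main theorem of~\cite{ACR} to every parahoric subgroup.

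For maximal $J$ the orbit $\Orb_J$ may be rigid, and then its normalized closure has no symplectic resolution unless it is a point. We obtain untwisted noncommutative crepant resolutions for seven such orbits, in all five exceptional types (Corollary~\ref{cor:rigid}).

\subsection{Related work}

Gukov and Witten~\cite{GW} proposed, on physical grounds, that S-duality can exchange rigid semisimple and rigid unipotent classes. Theorem~\ref{thm:hecke} for maximal $J$ may be seen as a categorical statement of this kind. The algebra $A_\varnothing$ is a version of the noncommutative Springer resolution of Bezrukavnikov--Mirkovi\'c~\cite{BM}; analogues for $T^*(G/P)$ appear in~\cite{BL,Pr}. For minimal orbits, Corollary~\ref{cor:rigid} is closely related to the rectangular Lefschetz collections on adjoint varieties found by Kuznetsov and Smirnov (see~\cite{Sm}).

Several of our arguments adapt known ideas. The behavior of tilting sheaves under proper direct image was studied in~\cite{BBM,Yu}, and Proposition~\ref{prop:push} follows the pattern of~\cite[\S5]{ACR}. The polynomial used in~\S\ref{ss:orbit} is modeled on Joseph's Goldie rank polynomials. Monadicity is used to pass from the Iwahori case to the parabolic case in~\cite{CD}; we use the separable form of monadicity from~\cite{Ba,Ch}.

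\subsection{Contents}

The results are stated in Section~\ref{s:statement}. Section~\ref{s:tilting} studies exotic tilting sheaves and their direct images. Theorems~\ref{thm:nccr} and~\ref{thm:abg} are proved in Section~\ref{s:proof}, and Theorem~\ref{thm:hecke} in Section~\ref{s:hecke}. Section~\ref{s:rigid} treats rigid orbits. Appendix~\ref{s:app} contains a formal lemma on separable algebras.

\section{Statement of the main results}
\label{s:statement}

\subsection{Notation}

Let $p$ be a prime, and let $\bk$ be $\overline{\mathbb Q}_p$ or $\overline{\mathbb F}_p$. In the second case we assume that $p$ is odd and very good for $G$. Let $B\subset G$ be the negative Borel subgroup, $\bX$ the weight lattice, and $(W,S)$ the Weyl group. Set $\cB=G/B$, $N=\dim\cB$ and $\tG=G\times\mathbb G_{\mathrm m}$. The group $\mathbb G_{\mathrm m}$ acts with weight $-2$ on $\fg$ and on the fibers of $\tN\to\cB$, and $\la1\ra$ denotes the twist by its tautological character.

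Let $\Waff=W\ltimes\bX$, with simple reflections $\Saff$ and length function $\ell$, using the conventions of~\cite{ACR,MR1}. For $\lambda\in\bX$ let $w_\lambda$ be the minimal element of $Wt_\lambda$, and let $\Wm$ be the set of these elements. The identification $\bX=W\backslash\Waff$ gives a right action $(\lambda,x)\mapsto\lambda\cdot x$ of $\Waff$ on $\bX$ by affine isometries.

The letters $J$ and $K$ denote proper subsets of $\Saff$. The group $W_J$ generated by $J$ is finite, and we write $N_J$ for its number of reflections. Set
\[
\WmJ=\{w\in\Waff\mid w\text{ is minimal in }wW_J\text{ and }wW_J\subset\Wm\}.
\]

Let $G^\vee$ be the dual group over an algebraically closed field of positive characteristic different from $p$. Let $\bP_J\subset LG^\vee$ be the standard connected parahoric subgroup of type $J$, and set
\[
\Fl_J=LG^\vee/\bP_J,\qquad \Fl=\Fl_\varnothing,\qquad \Gr'=\bP_S\backslash LG^\vee .
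\]
Mixed derived categories are bounded homotopy categories of parity complexes, as in~\cite{ARc}. We use two of the categories defined in~\cite[Appendix~A]{ACR}. The category $\Dmix_{\IW}(\Fl_J)$ is defined by the Whittaker condition of type $S$ on the left. The category $\Dmix_{\mathrm{Wh},J}(\Gr')$ is defined by the Whittaker condition of type $J$ on the right. In both, the standard and costandard objects are labeled by $\WmJ$. The results of that appendix apply to each connected component of our ind-varieties; see~\cite[Remark~4.2]{ACR}.

\subsection{The algebras $A_J$}

Set $\cD=\Db\Coh^{\tG}(\tN)$. The heart of the exotic t-structure on $\cD$ is a graded highest weight category~\cite{Be1,ARd,MR1}. If $w=w_\lambda$, we write $\Delta_w$, $\nabla_w$ and $T_w$ for the standard, costandard and indecomposable tilting objects attached to $\lambda$. Let $\cT$ be the category of tilting objects. It generates $\cD$ as a triangulated category.

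A subscript $\tN$, or a subscript naming an algebra, indicates \emph{non-equivariant} morphisms. We write $\md$ for the category of finitely generated right modules. The next statement is proved in~\S\ref{ss:bundle}.

\begin{prop}
\label{prop:bundle}
\begin{enumerate}
\item The objects of $\cT$ are vector bundles, and $\Ext^i_{\tN}(T,T')=0$ for $T,T'\in\cT$ and $i\ne0$.
\item Some $E\in\cT$ generates $\Db\Coh(\tN)$ as a thick subcategory.
\item Let $A=\End_{\tN}(E)$. The functor $\RHom_{\tN}(E,-)$ is an equivalence $\Db\Coh(\tN)\simto\Db\md(A)$, and likewise $G$- and $\tG$-equivariantly. The objects of $\cT$ become projective $A$-modules, and every object of $\md^{\tG}(A)$ is a quotient of one of them.
\end{enumerate}
\end{prop}

We fix such an $E$ and identify $\cD$ with $\Db\md^{\tG}(A)$. Let $\cK_J\subset\cT$ consist of the direct sums of objects $T_w\la n\ra$ with $w\in\Wm\smallsetminus\WmJ$. Let $I_J\subset A$ be the ideal of those endomorphisms of the vector bundle $E$ that factor through an object of $\cK_J$, and define
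\[
A_J=A/I_J .
\]
This is a finite $\bk[\fg]$-algebra with a compatible action of $\tG$. For any $A$-module $M$, the submodule $MI_J$ is the sum of the images of all $A$-linear maps from objects of $\cK_J$ to $M$.

\subsection{The orbit $\Orb_J$}

Let $e\in\fg$ be nilpotent, with Springer fiber $\cB_e$. Then $\cB_e$ has pure dimension $d_e=N-\frac12\dim(G\cdot e)$. Let $\sigma_e$ be the $\mathbb Q$-span of the polynomial functions
\[
\lambda\mapsto\int_Cc_1(\cO(\lambda))^{d_e}
\]
on $\bX$, where $C$ runs over the irreducible components of $\cB_e$. This is the irreducible Springer representation of $W$ attached to the trivial local system on $G\cdot e$, and it determines this orbit; see~\cite[\S13]{Ja2}.

Let $\pi_J$ be the product of the $N_J$ positive coroots $\alpha^\vee$ for which $s_\alpha$ is the linear part of a reflection in $W_J$. We denote by $\Orb_J$ the unique orbit $G\cdot e$ such that $\pi_J\in\sigma_e$. It has dimension $2(N-N_J)$. Its existence is known (see~\cite{Lu}), and will also follow from our proof.

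\begin{thm}
\label{thm:nccr}
Let $d=2(N-N_J)$.
\begin{enumerate}
\item The algebra $A_J$ has global dimension $d$, and is a Cohen--Macaulay $\bk[\fg]$-module of dimension~$d$.
\item Its center is the ring of functions on a connected, $G$-equivariant, finite \'etale cover $\widetilde\Orb_J$ of $\Orb_J$. The restriction of $A_J$ to $\widetilde\Orb_J$ is an Azumaya algebra.
\end{enumerate}
\end{thm}

In the terminology of~\cite{SV}, the algebra $A_J$ is thus a twisted noncommutative crepant resolution of $\bk[\widetilde\Orb_J]$. We do not compute the degree of the cover or the Brauer class in general.

\subsection{The equivalences}

Let $q:\Fl\to\Fl_J$ be the projection, and let $\Av_J:\Dmix_{\mathrm{Wh},\varnothing}(\Gr')\to\Dmix_{\mathrm{Wh},J}(\Gr')$ be the averaging functor.

\begin{thm}
\label{thm:abg}
For every $J$ there are equivalences of triangulated categories
\[
\Dmix_{\IW}(\Fl_J)\xrightarrow{\ \Theta_J\ }\Db\md^{\tG}(A_J)\xleftarrow{\ \Psi_J\ }\Dmix_{\mathrm{Wh},J}(\Gr')
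\]
with the following properties.
\begin{enumerate}
\item We have $\Theta_J\circ\la1\ra\cong\la1\ra\circ\Theta_J$ and $\Psi_J\circ\la1\ra\cong\la1\ra[1]\circ\Psi_J$.
\item Both $q_*$ and $\Av_J$ correspond to the functor $(-)\otimes^L_AA_J$.
\item Let $w\in\WmJ$. The module $T_w/T_wI_J$ corresponds to the indecomposable tilting object on $\Fl_J$, and to the indecomposable parity complex on $\Gr'$, labeled by $w$. The standard objects labeled by $w$ on the two sides have isomorphic images, and so do the costandard objects.
\item The functor $\Psi_J$ turns convolution with a spherical perverse parity sheaf into the tensor product with the corresponding tilting $G$-module.
\end{enumerate}
\end{thm}

Standard and costandard objects are perverse on both sides, by~\cite[Proposition~A.9]{ACR}. Transporting the two perverse t-structures gives the following.

\begin{cor}
\label{cor:hw}
The category $\Db\md^{\tG}(A_J)$ has two bounded t-structures whose hearts are graded highest weight categories with weight poset $\WmJ$. They have the same standard and costandard objects. The shift functor is $\la1\ra$ for the first (the exotic t-structure) and $\la1\ra[1]$ for the second.
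\end{cor}

Now let $\bk=\overline{\mathbb Q}_p$. Let $\cH(J,K)=\Db_c(\bP_J\backslash LG^\vee/\bP_K)$ be the usual equivariant constructible derived category. Let $\cS(J,K)$ be the derived category of $G$-equivariant dg right modules over $A_J^{\mathrm{op}}\otimes^L_{\bk[\fg]}A_K$ with finitely generated total cohomology. We regard its objects as $(A_J,A_K)$-bimodules. Since $A_K$ has finite global dimension, the product $\otimes^L_{A_K}$ preserves the finiteness condition. So $\cH$ and $\cS$ are bicategories whose objects are the proper subsets of $\Saff$.

\begin{thm}
\label{thm:hecke}
Assume that $\bk=\overline{\mathbb Q}_p$. There are equivalences of triangulated categories $\cH(J,K)\simto\cS(J,K)$ which together form an equivalence of bicategories. In particular, for every $J$ there is a monoidal equivalence
\[
\Db_c(\bP_J\backslash LG^\vee/\bP_J)\simto\Db\md^G\bigl(A_J^{\mathrm{op}}\otimes^L_{\bk[\fg]}A_J\bigr).
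\]
\end{thm}

\subsection{Strategy of proof}

The category $\cD$ is equivalent to $\Dmix_{\IW}(\Fl)$, so the monad $q^!q_*$ acts on equivariant $A$-modules. The key point is Proposition~\ref{prop:key}: the unit $A\to q^!q_*A$ is the quotient map $A\to A_J$. Geometric properties of $q$ then become algebraic properties of $A_J$. The stratification of $\Fl_J$ gives finite global dimension, and Poincar\'e duality along the fibers of $q$ gives the Cohen--Macaulay property. On Grothendieck groups $q_*$ is antisymmetrization under $W_J$, and this determines the orbit. Finally, in characteristic $0$ the monad is separable, so Theorem~\ref{thm:hecke} can be deduced from the Iwahori case.

\section{Exotic tilting sheaves and their direct images}
\label{s:tilting}

\subsection{Recollections}

We use the following facts from~\cite[\S\S3--4]{MR1}. The category $\cT$ is stable under tensoring with tilting $G$-modules~\cite[Proposition~4.10]{MR1}. Up to twist, $\cO(\lambda)$ is costandard if $\lambda$ is dominant, and standard if $\lambda$ is antidominant.

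For a triangulated category with a twist $\la1\ra$, let $\overline K$ denote its Grothendieck group modulo the relations $[X\la1\ra]=[X]$. Then $\overline K(\cD)=\Z[\bX]$, where $[\cO(\lambda)]=e^\lambda$, and we have
\begin{equation}
\label{eq:class}
[\nabla_{w_\lambda}]=e^\lambda .
\end{equation}
This is clear for dominant $\lambda$. If $s=s_\alpha\in S$ and $\la\lambda,\alpha^\vee\ra>0$, then up to twist $\nabla_{w_{s\lambda}}$ is the image of $\nabla_{w_\lambda}$ under the braid functor $\mathbb S^s$ of~\cite[\S3.1]{MR1}. The exact sequence given there for its kernel shows that this functor acts on $\Z[\bX]$ by
\[
e^\mu\mapsto e^\mu+(1-e^\alpha)\,e^{\rho-\alpha}\,\frac{e^{\mu-\rho+\alpha}-e^{s(\mu-\rho)}}{e^\alpha-1}=e^{s\mu},
\]
where $\rho$ is the half sum of the positive roots. This proves~\eqref{eq:class}.

\subsection{Proof of Proposition~\ref{prop:bundle}}
\label{ss:bundle}

A finite-dimensional $\tG$-module will be called tilting if it is tilting for $G$. The next lemma lets us pass from equivariant statements to non-equivariant ones.

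\begin{lem}
\label{lem:test}
\begin{enumerate}
\item Every finite-dimensional $\tG$-module is a quotient of a tilting module. Hence a map of rational $\tG$-modules is invertible if it becomes so after applying $\Hom_{\tG}(V,-)$ for every tilting $V$.
\item Let $C$ be a bounded complex of rational $\tG$-modules whose cohomology has finite-dimensional $\mathbb G_{\mathrm m}$-weight spaces, and let $i\in\Z$. If $\Hom(V,C[i])=0$ in the derived category for every tilting $V$, then $H^i(C)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
This is clear in characteristic $0$. In characteristic $p$ we treat one $\mathbb G_{\mathrm m}$-weight at a time. Let $M$ be a finite-dimensional $G$-module, and let $\mathrm{St}_r$ be the $r$-th Steinberg module. For $r\gg0$ all weights of the $B$-module $(p^r-1)\rho\otimes M$ are dominant. By Kempf's vanishing theorem, the induced module $\mathrm{St}_r\otimes M$ then has a good filtration. The same applies to its dual, so it is tilting. Tensor products of tilting modules are tilting~\cite[Chapter~II.E]{Ja1}, and $\mathrm{St}_r\otimes\mathrm{St}_r\otimes M$ surjects onto $M$. This proves~(1).

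For~(2), choose $r$ so that every $\mathrm{St}_r\otimes H^j(C)$ is tilting, and put $M=H^i(C)$. There are no higher extensions between tilting modules, so
\[
0=\Hom(\mathrm{St}_r\otimes\mathrm{St}_r\otimes M,C[i])=\Hom(\mathrm{St}_r\otimes M,\mathrm{St}_r\otimes C[i])=\End_G(\mathrm{St}_r\otimes M).
\]
Hence $M=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:bundle}]
Let $T\in\cT$, and let $Y$ have a costandard filtration. For $V$ tilting and $i\ne0$ we have
\[
\Hom(V,\RHom_{\tN}(T,Y)[i])=\Hom_{\cD}(T\otimes V,Y[i])=0 .
\]
By Lemma~\ref{lem:test}, $\Ext^i_{\tN}(T,Y)=0$ for $i\neq0$. Taking $Y=\cO(\lambda)$ with $\lambda$ sufficiently dominant, we see that the derived dual of $T$ is a sheaf. The same argument with $\Ext^i_{\tN}(\cO(-\lambda),T)$ shows that $T$ is a sheaf. As $\tN$ is smooth, $T$ is locally free. This proves~(1).

The variety $\tN$ is smooth and quasi-projective, so finitely many powers of an ample line bundle generate $\Db\Coh(\tN)$. Each of them lies in the triangulated category generated by $\cT$, which gives~(2).

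Thus $E$ is a tilting generator on a smooth variety that is projective over $\fg$. The equivalences in~(3) are the usual consequence; see~\cite[\S1.5]{BM}. An object $T\in\cT$ becomes a module of finite projective dimension with $\Ext^{>0}_A(T,A)=0$, so it is projective. By Lemma~\ref{lem:test}(1), every equivariant module is a quotient of some $E\otimes V$ with $V$ tilting.
\end{proof}

\subsection{The functor $q_*$}

Set $\cD_J=\Dmix_{\IW}(\Fl_J)$. By~\cite[Proposition~A.9]{ACR}, the heart of its perverse t-structure is a graded highest weight category. We write $\Delta^J_w$, $\nabla^J_w$ and $T^J_w$ for its standard, costandard and indecomposable tilting objects, and $\cT_J$ for its category of tilting objects. We have
\begin{equation}
\label{eq:orth}
\Hom(\Delta^J_w,\nabla^J_z\la n\ra[i])=
\begin{cases}\bk&\text{if $w=z$ and $n=i=0$,}\\0&\text{otherwise.}\end{cases}
\end{equation}
By induction on the support, any $X\in\cD_J$ is an iterated extension of those objects $\nabla^J_w\la n\ra[i]$ for which $\Hom(\Delta^J_w\la n\ra[i],X)\ne0$. The dual statement holds for standard objects.

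There is an equivalence $\cD\cong\cD_\varnothing$ that commutes with $\la1\ra$ and preserves standard and costandard objects, with their labels. It is the composition of the equivalence of~\cite{ARd,MR2} with the Koszul duality of~\cite[Theorem~7.4]{AMRW}, as in~\cite[\S\S3--4]{ACR}. The latter is stated for the neutral components of $\Gr'$ and $\Fl$; we extend it to the other components by right translation by elements of length $0$. From now on we identify $\cD$ with $\cD_\varnothing$.

The map $q$ is smooth and proper of relative dimension $N_J$, and the functors $q_*$ and $q^*$ preserve parity complexes~\cite[Propositions~A.2 and~A.3]{ACR}. Hence $q_*:\cD\to\cD_J$ has a left adjoint $q^*$ and a right adjoint
\begin{equation}
\label{eq:PD}
q^!\cong q^*\la-2N_J\ra[2N_J].
\end{equation}
Let $w\in\Wm$, and write $w=yx$ with $y$ minimal in $wW_J$ and $x\in W_J$. By~\cite[Lemma~A.8]{ACR},
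\begin{equation}
\label{eq:push}
\begin{gathered}
q_*\Delta_w\cong\Delta^J_y\la\ell(x)\ra[-\ell(x)],\qquad q_*\nabla_w\cong\nabla^J_y\la-\ell(x)\ra[\ell(x)]\qquad\text{if }y\in\WmJ,\\
q_*\Delta_w=q_*\nabla_w=0\qquad\text{otherwise.}
\end{gathered}
\end{equation}

Here $y$ is the minimal element of $WwW_J$. If $w=w_\lambda$, the orbit $\lambda\cdot W_J$ is therefore in bijection with $\Wm\cap yW_J$, and it is free exactly when $y\in\WmJ$. Define
\[
\Alt:\Z[\bX]\to\Z[\bX],\qquad\Alt(e^\lambda)=\sum_{x\in W_J}(-1)^{\ell(x)}e^{\lambda\cdot x}.
\]
This map is $\Z[\bX]^W$-linear. It kills $e^\lambda$ when the orbit of $\lambda$ is not free, because the stabilizer then contains a reflection. By~\eqref{eq:class} and~\eqref{eq:push}, we may identify $\overline K(\cD_J)$ with the image of $\Alt$, in such a way that $q_*$ induces $\Alt$.

\begin{prop}
\label{prop:push}
\begin{enumerate}
\item The functor $q_*$ sends $\cT$ to $\cT_J$.
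\item If $X$ has a standard filtration and $Y$ has a costandard filtration, then the map $\Hom(X,Y)\to\Hom(q_*X,q_*Y)$ is surjective.
\item We have $q_*T_w\cong T^J_w$ if $w\in\WmJ$, and $q_*T_w=0$ otherwise.
\item A morphism in $\cT$ is killed by $q_*$ if and only if it factors through an object of $\cK_J$.
\item The category $\cK_J$ is stable under tensoring with tilting $\tG$-modules.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $T\in\cT$. By~\eqref{eq:push}, the object $q_*T$ is an extension of objects $\Delta^J_y\la n\ra[i]$ with $i\le0$. It is also an extension of objects $\nabla^J_y\la n\ra[i]$ with $i\ge0$. So it is perverse. By~\eqref{eq:orth}, the groups $\Hom(q_*T,\nabla^J_y\la n\ra[1])$ and $\Hom(\Delta^J_y\la n\ra,q_*T[1])$ vanish, so it is tilting.

(2) We have $\Hom(X,Y[1])=0$ for all such $X$ and $Y$. The four lemma therefore reduces the claim to the case $X=\Delta_w\la n\ra$, $Y=\nabla_z$. By~\eqref{eq:orth} and~\eqref{eq:push}, the target vanishes unless $w=z\in\WmJ$ and $n=0$, and in that case it is one-dimensional. Let $C$ be the cone of a nonzero map $f:\Delta_w\to\nabla_w$. It is an extension of shifts and twists of objects $\Delta_u$ with $u<w$. No such $u$ lies in $wW_J$, so $\Hom(q_*C,\nabla^J_w[i])=0$ for all $i$. Hence $q_*f\ne0$.

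(3) By~(2), the ring $\End(q_*T_w)$ is a quotient of a local ring, so $q_*T_w$ is zero or indecomposable. If $w\in\WmJ$, then~\eqref{eq:push} shows that $\Delta^J_w$ occurs once in $q_*T_w$, and that all other standard factors have smaller labels. So $q_*T_w\cong T^J_w$. Now suppose that $w\notin\WmJ$ and $q_*T_w\ne0$. Then $q_*T_w\cong q_*T_y\la n\ra$ for some $y\in\WmJ$ and some $n$. Lift this isomorphism and its inverse using~(2). The two composites of the lifts are not nilpotent, hence are invertible. This gives $T_w\cong T_y\la n\ra$, which is absurd.

(4) One implication follows from~(3). For the other, we first prove the following claim, for $w\in\WmJ$ and $T\in\cT$:
\begin{equation}
\label{eq:claim}
\text{a morphism $T\to\nabla_w$ or $\Delta_w\to T$ killed by $q_*$ factors through $\cK_J$.}
\end{equation}
Complete the unit of adjunction to a triangle $C\to\nabla_w\to q^!q_*\nabla_w\to C[1]$. By adjunction, \eqref{eq:push} and the proof of~(2), the group $\Hom(\Delta_z\la n\ra[i],C)$ vanishes unless $z=wx$ with $x\in W_J\smallsetminus\{1\}$ and $i=\ell(x)-1$. So $C$ is an extension of objects $\nabla_z\la n\ra[i]$ with $z\notin\WmJ$ and $i\ge0$.

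Each of these objects $Y$ has the following property: for all $T\in\cT$, we have $\Hom(T,Y[1])=0$, and every map $T\to Y$ factors through $\cK_J$. Indeed, for $i>0$ there are no nonzero maps, and for $i=0$ every map lifts to $T_z\la n\ra$. This property is stable under extensions. To see this, take a triangle $Y'\to Y\to Y''\to Y'[1]$ and a map $f:T\to Y$. Factor the composite $T\to Y''$ through some $T''\in\cK_J$, and lift $T''\to Y''$ to $Y$. The difference between $f$ and the resulting map $T\to T''\to Y$ factors through $Y'$, hence through $\cK_J$.

So $C$ has this property. A map $T\to\nabla_w$ killed by $q_*$ factors through $C$, which proves the first half of~\eqref{eq:claim}. The second half is dual: the cone of $q^*q_*\Delta_w\to\Delta_w$ is an extension of objects $\Delta_z\la n\ra[i]$ with $z\notin\WmJ$ and $i\le0$.

Now let $T,T'\in\cT$. For each $w\in\Wm$ and $n\in\Z$, choose a basis of $\Hom(T,\nabla_w\la n\ra)$ and lift it to maps $T\to T_w\la n\ra$. Choose also a basis of $\Hom(\Delta_w\la n\ra,T')$ and extend it to maps $T_w\la n\ra\to T'$. For any such choices, the composites $T\to T_w\la n\ra\to T'$ form a basis of $\Hom(T,T')$; see~\cite[Theorem~3.1]{AST} and~\cite{BT}.

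For $w\in\WmJ$, choose the two bases so that they contain bases of the kernels of $q_*$. By~\eqref{eq:claim}, the lifts and extensions of the vectors in these kernels can be chosen to factor through $\cK_J$. Using~(2), we see that the number of composites that do not factor through $\cK_J$ is at most
\[
\sum_{w\in\WmJ,\ n\in\Z}\dim\Hom(q_*T,\nabla^J_w\la n\ra)\cdot\dim\Hom(\Delta^J_w\la n\ra,q_*T')=\dim\Hom(q_*T,q_*T').
\]
So the quotient of $\Hom(T,T')$ by the maps factoring through $\cK_J$ has at most this dimension. Since it surjects onto $\Hom(q_*T,q_*T')$, the two spaces are isomorphic.

(5) A tilting object with zero class in $\overline K(\cD_J)$ is zero. So $T\in\cT$ lies in $\cK_J$ if and only if $\Alt[T]=0$. This condition is stable under multiplication by $\Z[\bX]^W$.
\end{proof}

\section{Proof of Theorems~\ref{thm:nccr} and~\ref{thm:abg}}
\label{s:proof}

\subsection{The monad $q^!q_*$}

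For $T\in\cT$ we write $\overline T=T/TI_J=T\otimes_AA_J$. This is a projective $A_J$-module.

\begin{prop}
\label{prop:key}
For $T\in\cT$, the complex of $A$-modules $q^!q_*T$ is concentrated in degree $0$, and the unit $u:T\to q^!q_*T$ induces an isomorphism $\overline T\cong q^!q_*T$.
\end{prop}

\begin{proof}
Put $M=q^!q_*T$. For $T'\in\cT$ we have $\Hom(T',M[i])=\Hom(q_*T',q_*T[i])$, which vanishes for $i\ne0$ by Proposition~\ref{prop:push}(1). Taking $T'=E\otimes V$ and applying Lemma~\ref{lem:test}(2), we see that $M$ is a module.

Choose a surjection $T'\to M$ with $T'\in\cT$. By adjunction and Proposition~\ref{prop:push}(2), it factors through $u$. So $u$ is surjective.

The kernel of $u$ is the image of some map $f:T'\to T$ with $T'\in\cT$. Since $uf=0$, we have $q_*f=0$. By Proposition~\ref{prop:push}(4), the map $f$ factors through $\cK_J$, so $\ker u\subset TI_J$.

Finally, let $T''\in\cK_J$. For $V$ tilting, Proposition~\ref{prop:push}(5) gives
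\[
\Hom_{\tG}(V,\Hom_A(T'',M))=\Hom(q_*(T''\otimes V),q_*T)=0 .
\]
Hence $\Hom_A(T'',M)=0$, and $TI_J\subset\ker u$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:abg}}

Let $T,T'\in\cT$. Since $\overline T$ is projective over $A_J$ and $T$ is projective over $A$, Proposition~\ref{prop:key} gives
\begin{equation}
\label{eq:ff}
\begin{split}
\Hom_{\Db\md^{\tG}(A_J)}(\overline T,\overline{T'}[i])&=H^i\bigl(\tG,\Hom_A(T,\overline{T'})\bigr)\\
&=\Hom_{\cD}(T,q^!q_*T'[i])=\Hom_{\cD_J}(q_*T,q_*T'[i]).
\end{split}
\end{equation}
By Proposition~\ref{prop:push}, the functor $q_*$ identifies the additive quotient $\cT/\cK_J$ with $\cT_J$. The realization functor $\Kb\cT_J\to\cD_J$ is an equivalence. By~\eqref{eq:ff}, the assignment $T\mapsto\overline T$ therefore defines a fully faithful functor
\[
\Theta_J:\cD_J\cong\Kb\cT_J\cong\Kb(\cT/\cK_J)\longrightarrow\Db\md^{\tG}(A_J).
\]
The functor $\Theta_\varnothing$ is an equivalence, and is the identity on $\cT$. The functor $q_*$ is induced by an additive functor on parity complexes, so it commutes with realization functors; see~\cite[Proposition~2.3]{AMRW} and the proof of~\cite[Theorem~5.5]{ACR}. Hence
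\begin{equation}
\label{eq:comm}
\Theta_J(q_*X)\cong\Theta_\varnothing(X)\otimes^L_AA_J,
\end{equation}
naturally in $X\in\cD$.

We now show that $\Theta_J$ is essentially surjective. Write $D_w=\Theta_J(\Delta^J_w)$, and let $M\in\Db\md^{\tG}(A_J)$. By~\eqref{eq:comm} and adjunction,
\[
\bigoplus_{w\in\WmJ,\,n,\,i}\Hom(D_w\la n\ra[i],M)=\bigoplus_{w\in\WmJ,\,n,\,i}\Hom_{\cD}\bigl(\Delta_w\la n\ra[i],\Theta_\varnothing^{-1}(M|_A)\bigr).
\]
This space is finite-dimensional, because the costandard objects generate $\cD$. If it is zero, then $\Hom(\overline T,M[i])=0$ for all $T\in\cT$ and all $i$, so $M=0$ by Lemma~\ref{lem:test}.

Otherwise, refine the Bruhat order on $\WmJ$ to a total order with finite initial segments. Let $w$ be the largest label that contributes, and let $M'$ be the cone of the evaluation map
\[
\bigoplus_{n,i}\Hom(D_w\la n\ra[i],M)\otimes D_w\la n\ra[i]\longrightarrow M .
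\]
The standard objects form a graded exceptional set, so only labels smaller than $w$ contribute for $M'$. By induction $M'$ lies in the image of $\Theta_J$, and then so does $M$.

Next we construct $\Psi_J$. By~\cite[Propositions~7.2 and~8.4]{ARd}, in the normalization of~\cite[\S5]{ACR}, the category $\cT$ is equivalent to the category of Iwahori-constructible parity complexes on $\Gr'$. This equivalence preserves labels, sends $\la1\ra$ to the cohomological shift by $-1$, and matches the tensor product with tilting modules and convolution. By~\cite[Proposition~A.6]{ACR}, the functor $\Av_J$ then identifies $\cT/\cK_J$ with the category of $J$-Whittaker parity complexes. We define $\Psi_J$ as the composition
\[
\Dmix_{\mathrm{Wh},J}(\Gr')\cong\Kb(\cT/\cK_J)\simto\Db\md^{\tG}(A_J).
\]
Properties~(1), (2) and the first assertion of~(3) hold by construction. Property~(4) holds because $\Av_J$ commutes with convolution on the other side.

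It remains to compare standard objects. In either category, let $C_w$ be the indecomposable tilting or parity object labeled by $w$. Consider the triangulated subcategory generated by the twists of the $C_y$ with $y<w$. The standard object labeled by $w$ is the projection of $C_w$ to its left orthogonal, and the costandard object is the projection to its right orthogonal. Since $\Psi_J^{-1}\Theta_J$ matches the objects $C_w$, it matches these projections. \qed

\begin{rmk}
Suppose that $J\subset S$, and let $P_J\subset G$ be the corresponding parabolic subgroup. The proof of~\cite[Theorem~5.5]{ACR} shows that the translation functor $\Pi_J$ identifies $\cT/\cK_J$ with the category of exotic tilting sheaves on $T^*(G/P_J)$. This functor commutes with tensoring by $G$-modules. By Lemma~\ref{lem:test} and~\eqref{eq:ff}, the object $\Pi_JE$ is a tilting generator with endomorphism algebra $A_J$. So in this case $A_J$ is derived equivalent to $T^*(G/P_J)$, equivariantly and over $\fg$.
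\end{rmk}

\subsection{Proof of Theorem~\ref{thm:nccr}(1)}

\begin{lem}
\label{lem:gldim}
The algebra $A_J$ is nonzero and has finite global dimension.
\end{lem}

\begin{proof}
The group $W_J$ has free orbits on $\bX$, so $\WmJ\ne\varnothing$ and $A_J\neq0$. Let $M$ be the largest semisimple quotient of the fiber of $A_J$ at $0\in\fg$. It is a $\tG$-equivariant module. By Theorem~\ref{thm:abg} it is isomorphic to a bounded complex of modules $\overline T$, so it has finite projective dimension. Now $M$ is the quotient of $A_J$ by its graded radical. Minimal graded resolutions therefore show that the graded global dimension of $A_J$ is finite. For a $\Z$-graded ring, this implies that the global dimension is finite.
\end{proof}

\begin{lem}
\label{lem:duality}
Let $c=2N_J$. Then $\Ext^i_A(A_J,A)=0$ for $i\ne c$, and $\Ext^c_A(A_J,A)\cong A_J$ as a left $A$-module.
\end{lem}

\begin{proof}
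We have $A_J=q^!q_*E$ by Proposition~\ref{prop:key}. For $T\in\cT$, the isomorphism~\eqref{eq:PD} gives
\begin{equation}
\label{eq:dual}
\Hom_{\cD}(A_J,T[i])\cong\Hom_{\cD_J}(q_*E\la-c\ra,q_*T[i-c]),
\end{equation}
naturally in $T$. The right-hand side vanishes for $i\ne c$. Taking $T=E\otimes V^*$ and applying Lemma~\ref{lem:test}(2), we obtain the first assertion.

Let $\Omega=\Ext^c_A(A_J,A)$. For $i=c$, the isomorphism~\eqref{eq:dual} now reads
\begin{equation}
\label{eq:dual2}
(T\otimes_A\Omega)^{\tG}\cong(T\otimes_AA_J\la c\ra)^{\tG}.
\end{equation}
If $T\in\cK_J$, we may apply this to every $T\otimes V^*$ with $V$ tilting, and we find that $T\otimes_A\Omega=0$. Hence $I_J\Omega=0$.

Let $\theta\in\Omega$ correspond to $1\in A_J$ when $T=E\la-c\ra$. Every element on the right of~\eqref{eq:dual2} is the class of a morphism $E\la-c\ra\to T$, by Proposition~\ref{prop:push}(2). By naturality, \eqref{eq:dual2} is therefore induced by the map $A_J\la c\ra\to\Omega$, $a\mapsto a\theta$. This map is an isomorphism by Lemma~\ref{lem:test}(1).
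\end{proof}

Let $r=\dim\fg-2N$. The canonical bundle of $\tN$ is trivial, so Grothendieck duality gives an isomorphism of $A$-bimodules $\RHom_{\bk[\fg]}(A,\bk[\fg])\cong A[-r]$. Combined with Lemma~\ref{lem:duality}, this gives an isomorphism of left modules
\[
\RHom_{\bk[\fg]}(A_J,\bk[\fg])\cong A_J[-r-2N_J].
\]
So $A_J$ is Cohen--Macaulay of pure dimension $d=2(N-N_J)$.

Choose a graded Noether normalization $Q=\bk[x_1,\dots,x_d]$ of the image of $\bk[\fg]$ in $A_J$. Then $A_J$ is free over $Q$, and $\Hom_Q(A_J,Q)\cong A_J$ as a left $A_J$-module. Let $\mathfrak p\subset Q$ be a prime ideal, put $\Lambda=A_J\otimes_QQ_{\mathfrak p}$, and let $M$ be a simple left $\Lambda$-module. Then
\[
\Ext^i_\Lambda(M,\Lambda)\cong\Ext^i_{Q_{\mathfrak p}}(M,Q_{\mathfrak p}),
\]
which is nonzero exactly for $i=\dim Q_{\mathfrak p}$. By Lemma~\ref{lem:gldim} the projective dimension of $M$ is finite, so it equals $\dim Q_{\mathfrak p}$. Taking $\mathfrak p$ maximal shows that $A_J$ has global dimension $d$. Taking $\mathfrak p=0$ shows that
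\begin{equation}
\label{eq:ss}
A_J\otimes_Q\operatorname{Frac}(Q)\ \text{ is a semisimple algebra.}
\end{equation}

\subsection{The center}

\begin{lem}
\label{lem:connected}
The algebra $A_J$ has no central idempotents other than $0$ and $1$.
\end{lem}

\begin{proof}
Fix an open chamber $\mathfrak C$ for the action of $W_J$ on $\bX\otimes\mathbb R$. The elements $a_\lambda=\Alt(e^\lambda)$, for $\lambda\in\bX\cap\mathfrak C$, form a basis of $\overline K(\Db\md^{\tG}(A_J))$. Up to sign, they are the classes of the costandard objects. By~\eqref{eq:comm}, tensoring with a $G$-module acts on this group as multiplication by its character.

A nontrivial central idempotent is fixed by the connected group $\tG$. It therefore splits the category into two nonzero factors, each stable under tensoring with $G$-modules. The costandard objects are indecomposable and generate the category. So the basis $(a_\lambda)$ is divided into two nonempty parts, each spanning a $\Z[\bX]^W$-submodule.

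Take $a_\lambda$ and $a_\mu$ in different parts, and consider
\[
\Bigl(\sum_{\nu\in W(\mu-\lambda)}e^\nu\Bigr)\,a_\lambda=\sum_{\nu\in W(\mu-\lambda)}\Alt(e^{\lambda+\nu}).
\]
A term contributes to the coefficient of $a_\mu$ only if $\lambda+\nu=\mu\cdot x$ for some $x\in W_J$. In that case $\|\mu\cdot x-\lambda\|=\|\mu-\lambda\|$. Since $\lambda$ and $\mu$ lie in the same open chamber, this forces $x=1$. So the coefficient of $a_\mu$ is $1$, a contradiction.
\end{proof}

Let $Z$ be the center of $A_J$, and let $Y=\Spec Z$. Normality of $Z$ is related to general results on homologically homogeneous rings~\cite{BH}; here the group action gives a direct proof in any characteristic.

The $Q$-module $Z$ is the kernel of a map between free $Q$-modules, given by commutators with a finite set of generators of $A_J$. It is therefore reflexive. So $Y$ has pure dimension $d$ and satisfies Serre's condition $(S_2)$. By~\eqref{eq:ss}, it is reduced.

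The map $Y\to\fg$ is finite and $G$-equivariant, with image in the nilpotent cone. Hence $Y$ has finitely many $G$-orbits, all of even dimension. The union $Y^\circ$ of the $d$-dimensional orbits is open and smooth, and its complement has codimension at least $2$. So $Y$ is normal and $Z=\bk[Y^\circ]$. By Lemma~\ref{lem:connected}, the variety $Y$ is irreducible, and $Y^\circ$ is a single orbit.

Let $y\in Y^\circ$ have image $e\in\fg$. The stabilizer of $y$ is a subgroup scheme of the centralizer $G_e$, of the same dimension. Under our assumptions $G_e$ is smooth, so this stabilizer contains $G_e^\circ$. Hence $Y^\circ\to G\cdot e$ is finite \'etale.

By~\eqref{eq:ss}, the generic fiber of $A_J$ over $Y$ is a central simple algebra. The Azumaya locus is thus nonempty, open and $G$-stable, so it contains $Y^\circ$.

\subsection{The orbit}
\label{ss:orbit}

To finish the proof of Theorem~\ref{thm:nccr}, we must show that $G\cdot e=\Orb_J$. Since this orbit has dimension $d$, we know that $\dim\cB_e=N_J$.

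Let $M$ be a simple $A_J$-module supported at $e$. Regard it as an $A$-module, and let $\mathcal M\in\Db\Coh(\tN)$ be the corresponding complex, which is supported on $\cB_e$. Define a linear form on $\overline K(\cD)=\Z[\bX]$ by
\[
\varphi([X])=\sum_i(-1)^i\dim\Ext^i_{\tN}(X,\mathcal M).
\]
It is nonzero, since $\varphi([E])=\dim M$. By the Riemann--Roch theorem, $\lambda\mapsto\varphi(e^\lambda)$ is a polynomial of degree at most $N_J$, and its homogeneous part of degree $N_J$ belongs to $\sigma_e$.

The form $\varphi$ vanishes on the classes of objects of $\cK_J$. By Proposition~\ref{prop:push}(3), these classes span the kernel of $\Alt$. Hence
\[
\varphi(e^{\lambda\cdot x})=(-1)^{\ell(x)}\varphi(e^\lambda)\qquad\text{for }x\in W_J .
\]
So our polynomial vanishes on the $N_J$ affine hyperplanes fixed by the reflections of $W_J$. It must be a nonzero multiple of the product of their equations. Its leading term is then a nonzero multiple of $\pi_J$, and $\pi_J\in\sigma_e$. \qed

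\section{Proof of Theorem~\ref{thm:hecke}}
\label{s:hecke}

In this section $\bk=\overline{\mathbb Q}_p$.

\subsection{The Iwahori case}

We use the following two results.
\begin{enumerate}
\item[(H1)] There is a monoidal triangulated equivalence $\cH(\varnothing,\varnothing)\cong\Db\Coh^G(\tN\times^L_\fg\tN)$ \cite[Theorem~1]{Be2}.
\item[(H2)] There is an equivalence $\Db_{\IW}(\Fl)\cong\Db\Coh^G(\tN)$ that is compatible with the actions of the two categories in~(H1); see~\cite{AB} and~\cite[Theorem~2]{Be2}. It sends the standard and costandard perverse sheaves labeled by $w$ to $\Delta_w$ and $\nabla_w$; see~\cite[\S4]{Be1}.
\end{enumerate}
Here $\Db_{\IW}$ is the ordinary Iwahori--Whittaker derived category. As in~\cite{AB}, we put the Whittaker condition on the left, so that the Hecke category acts on the right.

The tilting generator $E$ identifies the second category in~(H1) with $\cS(\varnothing,\varnothing)$. Convolution becomes the tensor product of bimodules, and the action on $\Db\Coh^G(\tN)=\Db\md^G(A)$ becomes $(M,X)\mapsto M\otimes^L_AX$. We denote the resulting monoidal equivalence by
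\[
\Phi:\cH(\varnothing,\varnothing)\simto\cS(\varnothing,\varnothing).
\]

Forgetting the $\mathbb G_{\mathrm m}$-action takes $T_w$ to a tilting object. It stays indecomposable, since a finite-dimensional graded algebra with local degree-zero part is local. So under~(H2) it is the indecomposable tilting perverse sheaf labeled by $w$.

Consider the ordinary functor $q_*:\Db_{\IW}(\Fl)\to\Db_{\IW}(\Fl_J)$. Standard and costandard objects are perverse in these categories. Formulas~\eqref{eq:orth}, \eqref{eq:PD} and~\eqref{eq:push} hold with the twists $\la n\ra$ deleted; for the last one, see~\cite[Lemma~A.1]{ACR}. These are the only properties of $q_*$ used in the proofs of Propositions~\ref{prop:push} and~\ref{prop:key}. Moreover, Lemma~\ref{lem:test} holds for arbitrary complexes of rational $G$-modules, by complete reducibility. The same proofs therefore show that, in $\Db\md^G(A)$,
\begin{equation}
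\label{eq:key2}
\text{the unit $E\to q^!q_*E$ is isomorphic to the quotient map $A\to A_J$.}
\end{equation}

\subsection{Two algebra objects}

We will apply Lemma~\ref{lem:sep} to $\cH$ and to $\cS$. All the categories $\cH(J,K)$ and $\cS(J,K)$ have bounded t-structures, so they are idempotent complete.

In $\cH$, let $f_J\in\cH(\varnothing,J)$ be the constant sheaf on $\bP_J$. Let $g_J\in\cH(J,\varnothing)$ be the constant sheaf on $\bP_J$, shifted by $[2N_J]$. Right convolution with these objects gives $q_*$ and $q^!$, and they form an adjoint pair. The algebra $\omega_J=f_Jg_J$ is the dualizing complex of $\bP_J/\bP_\varnothing$.

The counit $g_Jf_J\to1_J$ is the trace map $\pi_*\bk[2N_J]\to\bk$, where $\pi$ is the map from the classifying stack of $\bP_\varnothing$ to that of $\bP_J$. Choose a $\bP_J$-equivariant ample line bundle on $\bP_J/\bP_\varnothing$. The $N_J$-th power of its Chern class defines a morphism $\bk\to\pi_*\bk[2N_J]$. The composite with the trace is multiplication by a positive integer. So the counit is a split epimorphism, and $\omega_J$ is separable.

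In $\cS$, let $f_J$ and $g_J$ be $A_J$, regarded as an $(A,A_J)$-bimodule and as an $(A_J,A)$-bimodule respectively. This is the adjoint pair given by extension and restriction of scalars, and $f_Jg_J$ is the algebra $A_J$.

\begin{prop}
\label{prop:algebra}
There is an isomorphism of algebras $\Phi(\omega_J)\cong A_J$ in $\cS(\varnothing,\varnothing)$.
\end{prop}

\begin{proof}
Let $X=\Phi(\omega_J)$, with unit $\eta:A\to X$. Letting $\eta$ act on the module $E=A$ gives its underlying map of right $A$-modules. By~(H2), this map is isomorphic to the unit $E\to q^!q_*E$. By~\eqref{eq:key2}, the complex $X$ is therefore concentrated in degree $0$, and $\eta$ is surjective with kernel $I_J$. Objects of $\cS(\varnothing,\varnothing)$ concentrated in degree $0$ are ordinary equivariant bimodules. So $\eta$ induces an isomorphism $A_J\cong X$ in $\cS(\varnothing,\varnothing)$.

The complex $X\otimes^L_AX$ lies in nonpositive degrees, and $\eta\otimes1:X\to X\otimes^L_AX$ is an isomorphism on $H^0$. Composition with $\eta\otimes1$ is thus a bijection $\Hom(X\otimes^L_AX,X)\to\Hom(X,X)$. So there is only one multiplication on $X$ with unit $\eta$, and our isomorphism respects the algebra structures.
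\end{proof}

\subsection{Conclusion of the proof}

By Proposition~\ref{prop:algebra}, the algebra $A_J$ is separable in $\cS(\varnothing,\varnothing)$. Restriction of scalars $\cS(J,J)\to\cS(\varnothing,\varnothing)$ is conservative. By Lemma~\ref{lem:sep}(1), the counits in $\cS$ are therefore split epimorphisms as well.

Lemma~\ref{lem:sep}(2) now identifies $\cH(J,K)$ with the category of $(\omega_J,\omega_K)$-bimodules in $\cH(\varnothing,\varnothing)$. It identifies $\cS(J,K)$ with the category of $(A_J,A_K)$-bimodules in $\cS(\varnothing,\varnothing)$. On both sides, distinguished triangles are detected on the underlying objects, and composition is the relative tensor product. The monoidal triangulated equivalence $\Phi$ matches the algebras, so it matches all of these structures. \qed

\section{Application: rigid nilpotent orbits}
\label{s:rigid}

We continue to assume that $\bk=\overline{\mathbb Q}_p$. A noncommutative crepant resolution of a normal Gorenstein domain $Z$ is an algebra $\End_Z(M)$, with $M$ a nonzero finitely generated reflexive module, that is maximal Cohen--Macaulay and has finite global dimension~\cite{VdB}.

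\begin{cor}
\label{cor:rigid}
For each orbit in the table below, the normalization of the orbit closure has a noncommutative crepant resolution, namely $A_J$. It has no symplectic resolution.
\end{cor}

\begin{center}
\begin{tabular}{ccccc}
$G$ & type of $W_J$ & $\dim\Orb_J$ & $\Orb_J$ & reductive centralizer\\ \hline
$G_2$ & $A_2$ & $6$ & $A_1$ & $A_1$\\
$G_2$ & $A_1\times A_1$ & $8$ & $\widetilde A_1$ & $A_1$\\
$F_4$ & $B_4$ & $16$ & $A_1$ & $C_3$\\
$E_6$ & $A_5\times A_1$ & $40$ & $3A_1$ & $A_2\times A_1$\\
$E_7$ & $D_6\times A_1$ & $64$ & $(3A_1)'$ & $C_3\times A_1$\\
$E_8$ & $E_7\times A_1$ & $112$ & $3A_1$ & $F_4\times A_1$\\
$E_8$ & $D_8$ & $128$ & $4A_1$ & $C_4$
\end{tabular}
\end{center}

\begin{proof}
We use the tables in~\cite[\S13.1]{Ca} and~\cite[\S8.4]{CM}. In each row there is only one orbit of dimension $2(N-N_J)$, so it is $\Orb_J$. It is rigid, hence not Richardson, so there is no symplectic resolution by~\cite{Fu}.

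Let $e\in\Orb_J$. Its centralizer $G_e$ is connected, so $\widetilde\Orb_J=\Orb_J$. The reductive part of $G_e$ is semisimple, of the type listed. Its center contains $Z(G)$ and the element $h(-1)$, where $h$ is a Jacobson--Morozov cocharacter for $e$. Since $e$ is not even, $h(-1)\notin Z(G)$. So this center has order at least $2|Z(G)|$. In each row, that is the order of the center of the simply connected group of the listed type. Hence $G_e$ is simply connected.

The group $G_e$ acts on the fiber of $A_J$ at $e$, which is a matrix algebra. This projective representation lifts to a linear one. So the restriction of $A_J$ to $\Orb_J$ is the endomorphism algebra of an equivariant vector bundle. Let $M$ be its module of sections. Since $A_J$ is reflexive and the boundary of $\Orb_J$ has codimension at least $2$, we have $A_J\cong\End_{\bk[\Orb_J]}(M)$. We conclude by Theorem~\ref{thm:nccr}.
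\end{proof}

\appendix

\section{Separable algebras in triangulated bicategories}
\label{s:app}

The lemma below is a two-sided form of the results on separable monads in~\cite{Ba,Ch}.

Let $\fB$ be a bicategory with a distinguished object $\varnothing$, with composition written from left to right. Assume that each $\fB(J,K)$ is triangulated and idempotent complete, and that composition is exact in each variable. For each object $J$, suppose we are given an adjoint pair $f_J\in\fB(\varnothing,J)$, $g_J\in\fB(J,\varnothing)$, with unit $1_\varnothing\to f_Jg_J$ and counit $\varepsilon_J:g_Jf_J\to1_J$. Then $a_J=f_Jg_J$ is an algebra in $\fB(\varnothing,\varnothing)$. It is called \emph{separable} if its multiplication $\mu:a_Ja_J\to a_J$ has a section that is a map of bimodules. Define
\[
\mathsf U:\fB(J,K)\to\fB(\varnothing,\varnothing),\qquad\mathsf U(X)=f_JXg_K .
\]
The object $\mathsf U(X)$ is naturally an $(a_J,a_K)$-bimodule.

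\begin{lem}
\label{lem:sep}
\begin{enumerate}
\item If $\varepsilon_J$ is a split epimorphism, then $a_J$ is separable. The converse holds if $\mathsf U$ is conservative on $\fB(J,J)$.
\item Suppose that every $\varepsilon_J$ is a split epimorphism. Then $\mathsf U$ is an equivalence from $\fB(J,K)$ to the category of $(a_J,a_K)$-bimodules. A triangle is distinguished if and only if its image in $\fB(\varnothing,\varnothing)$ is distinguished. For $X\in\fB(J,K)$ and $Y\in\fB(K,L)$, the map $\varepsilon_K$ induces an isomorphism
\[
\mathsf U(X)\otimes_{a_K}\mathsf U(Y)\simto\mathsf U(XY),
\]
compatibly with units and associativity.
\end{enumerate}
\end{lem}

\begin{proof}
The functor $\mathsf U$ has the left adjoint $\mathsf V(M)=g_JMf_K$, and $\mathsf U\mathsf V(M)=a_JMa_K$ is the free bimodule on $M$. Hence
\begin{equation}
\label{eq:free}
\Hom(\mathsf VM,X)\simto\Hom_{\mathrm{bimod}}(\mathsf U\mathsf VM,\mathsf UX).
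\end{equation}

(1) If $s$ is a section of $\varepsilon_J$, then $\mathsf U(s)$ is a bimodule section of $\mu=\mathsf U(\varepsilon_J)$. Conversely, let $\sigma$ be a bimodule section of $\mu$. By~\eqref{eq:free}, the idempotent $\sigma\mu$ comes from an idempotent of $g_Jf_J=\mathsf V(1_\varnothing)$. The restriction of $\varepsilon_J$ to the image of this idempotent becomes invertible after applying $\mathsf U$. So it is invertible, and $\varepsilon_J$ splits.

(2) Sections of $\varepsilon_J$ and $\varepsilon_K$ give a section of the counit $\mathsf V\mathsf U\to\mathrm{id}$, as a morphism of exact functors. So every $X$ is a direct summand of $\mathsf V\mathsf UX$, and~\eqref{eq:free} implies full faithfulness. By separability, every bimodule is a direct summand of a free one. Idempotent completeness then gives essential surjectivity.

A triangle is a direct summand of its image under $\mathsf V\mathsf U$, and a direct summand of a distinguished triangle is distinguished. This proves the assertion about triangles.

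Finally, put $c=g_Kf_K$, and let $s$ be a section of $\varepsilon_K$. The diagram $cc\rightrightarrows c\to1_K$ formed from $\varepsilon_K$ is a coequalizer, split by $s$ and $s\,\mathrm{id}_c$. Split coequalizers are preserved by every functor. Applying $f_JX(-)Yg_L$ gives the coequalizer
\[
\mathsf U(X)\,a_K\,\mathsf U(Y)\rightrightarrows\mathsf U(X)\,\mathsf U(Y)\to\mathsf U(XY),
\]
which defines the relative tensor product. The compatibility with units and associativity follows from the naturality of the counits.
\end{proof}

\end{document}
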